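\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\KS}{\mathsf{KS}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
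\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{The Hodge--Riemann relations for families of Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic cyclic homology of a family of saturated Calabi--Yau categories has a Hodge filtration, a flat connection and a flat pairing. We prove that these form a polarized real variation of Hodge structures in the sense of Griffiths, with integral monodromy, under two hypotheses. The first is that the monodromy is semisimple, which is necessary. The second is a linear condition on the Yukawa coupling at one point. It holds for complete families of $2$-Calabi--Yau categories with at least three moduli, and for complete families of $3$-Calabi--Yau categories with at least five moduli and general Yukawa cubic. The categories are not assumed to be related to any algebraic variety.
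\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polarizations in mirror symmetry}

A polarized variation of Hodge structures of weight $d$ has an algebraic half and an archimedean half. The algebraic half is a vector bundle $V$ with a filtration $F$, a flat connection $\nabla$ satisfying Griffiths transversality, and a flat pairing $Q$. The archimedean half is a flat real structure $x\mapsto \bar x$, for which $Q$ is real and the \emph{Hodge--Riemann relations} hold:
\begin{equation}\label{eq:HR}
V_s=\bigoplus_j V^{j,d-j}_s,\quad V^{j,d-j}:=F^j\cap \overline{F^{d-j}},\qquad i^{2j-d}\,Q(x,\bar x)>0\ \text{ for } 0\neq x\in V_s^{j,d-j}.
\end{equation}

Sheridan \cite{Sh} establishes the algebraic half for the cyclic homology of a family of saturated (that is, smooth and proper) Calabi--Yau categories, using Getzler's connection \cite{Ge} and Shklyarov's pairing. This half is what is needed to extract curve counts from homological mirror symmetry \cite{GPS}, and the word `polarized' in \cite{Sh} refers only to the pairing. The global theory of period maps depends on the other half. The Weil--Petersson metric, the orbit theorems of Schmid and the hyperbolicity of moduli spaces all come from \eqref{eq:HR}.

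Katzarkov, Kontsevich and Pantev \cite{KKP} conjectured that the periodic cyclic homology of a saturated category carries a pure Hodge structure, and Blanc \cite{Bl} proposed topological $K$-theory as the lattice. For an admissible subcategory of the derived category of a smooth projective variety, the Hodge structure is inherited from the variety \cite{Bl,Pe}. For general saturated categories, the main theorems come from positive or mixed characteristic. They include Hodge-to-de Rham degeneration \cite{Ka,Mat}, the local monodromy theorem \cite{PVV}, and the $p$-adic de Rham comparison \cite{Mats}. None of them gives an inequality such as \eqref{eq:HR}.

In this paper we deduce \eqref{eq:HR} from characteristic $p$, for Calabi--Yau families with enough moduli.

\subsection{Standing notation}\label{sec:not}

Let $S$ be a smooth connected affine variety over $\C$, and let $d\geq 1$. A \emph{family of $d$-Calabi--Yau categories} over $S$ is a smooth and proper $\Z$-graded $\mathsf{dg}$ algebra $\cC$ over $\cO(S)$ whose diagonal bimodule satisfies $\Delta^\vee\simeq\Delta[d]$. It is \emph{connected} if $\HH^0(\cC_s)=\C$ for all $s\in S$.

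We put $\cH:=\HP_d(\cC/S)$. This is a vector bundle, filtered by subbundles $F^j$ with $\gr^j_F\cH=\HH_{2j-d}(\cC/S)$ \cite{Ka,Mat}. The graded pieces vanish unless $0\le j\le d$ \cite[Theorem 1.1]{BGW}. The Getzler--Gauss--Manin connection $\nabla$ is flat and satisfies Griffiths transversality. For a tangent vector $v$, the induced operator $\theta_v\colon\gr^j\to\gr^{j-1}$ is, up to sign, cap product with the Kodaira--Spencer class $\KS(v)\in\HH^2$.

By \cite[Theorem A]{Sh}, the higher residue pairing gives a perfect flat $(-1)^d$-symmetric pairing $Q$ on $\cH$, with $(F^j)^\perp=F^{d+1-j}$. It is defined there over the field $\C(S)$, and it extends over $S$ because it is flat.

A \emph{variable part} of $\cH$ is a summand $V$ in an orthogonal decomposition $\cH=V\oplus N$, compatible with $\nabla$ and $F$, such that $N$ has finite monodromy. One may take $N=0$. In even dimension, $N$ is typically spanned by Chern characters of objects defined over $S$.

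We write $r$ for the rank of $V$, $E=\bigoplus E^j$ for $\gr_FV$, and $\fg\subset\End V$ for the bundle of $Q$-skew endomorphisms.

\subsection{Main result}

\begin{defn}\label{def:inflex}
We say that $V$ is \emph{cyclic} at $s$ if $E^d_s$ is a line $\C\Omega$ which generates $E_s$ under the operators $\theta_v$. In that case
\[E_s\cong A:=P/I,\qquad P:=\Sym T_sS,\]
for a homogeneous ideal $I$. The algebra $A$ is Gorenstein, and it is determined by the \emph{Yukawa coupling} $Y(f):=Q(\Omega,f(\theta)\Omega)$, $f\in P_d$.

We say that $V$ is \emph{inflexible} at $s$ if it is cyclic there and
\[\Hom_P(I,A)_{-w}=0\qquad\text{for } w=2,4,6,\ldots,\]
where the subscript denotes the maps which lower degree by $w$.
\end{defn}

For a connected family, $A$ is the subalgebra of $\HH^{\mathrm{even}}(\cC_s)$ generated by the Kodaira--Spencer classes. Deciding whether it is inflexible is a finite computation in linear algebra.

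\begin{main}\label{thm:A}
Let $\cC$ be a family of $d$-Calabi--Yau categories over $S$, and let $V$ be a variable part of its periodic cyclic homology. Suppose that $V$ is inflexible at one point and has semisimple monodromy. Then:
\begin{enumerate}
\item\label{it:HR} There is a unique flat real structure on $V$ for which $Q$ is real and the Hodge--Riemann relations \eqref{eq:HR} hold at every point of $S$.
\item\label{it:rig} The local system $V$ is irreducible, and $H^1(S,\fg)=0$.
\item\label{it:int} The monodromy group is conjugate to a subgroup of $GL_r(\cO_K)$, for some number field $K$.
\end{enumerate}
\end{main}

A polarized variation of Hodge structures has semisimple monodromy \cite[1.13]{De87}. So once $V$ is inflexible at a point, \eqref{it:HR} holds \emph{if and only if} the monodromy is semisimple. In dimensions two and three we can say when inflexibility holds.

\begin{maincor}\label{cor:B}
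Let $\cC$ be a connected family of $d$-Calabi--Yau categories.
\begin{enumerate}
\item Let $d=2$. Let $V\supset F^2\cH$ be a variable part of rank at least $5$, such that $T_sS\to\Hom(E^2_s,E^1_s)$ is surjective for some $s$. If $V$ has semisimple monodromy, the conclusions of Theorem \ref{thm:A} hold.
\item Let $d=3$. For each $h\ge5$ there is a dense Zariski-open set $\mathcal U_h$ of cubic forms in $h$ variables with the following property. Suppose that, for some $s$, the map $\KS\colon T_sS\to\HH^2(\cC_s)\cong\C^h$ is surjective and the cubic $\xi\mapsto\xi^3\in\HH^6(\cC_s)\cong\C$ lies in $\mathcal U_h$. If $\cH$ has semisimple monodromy, the conclusions of Theorem \ref{thm:A} hold for $V=\cH$.
\end{enumerate}
\end{maincor}

\begin{rmk}
The hypothesis is checked at one point, but the conclusion holds for every fibre $\cC_s$. In particular $i^dQ(\Omega,\bar\Omega)>0$ everywhere. By Griffiths' curvature formula, $-\log\big(i^dQ(\Omega,\bar\Omega)\big)$ is then a K\"ahler potential wherever $v\mapsto\theta_v\Omega$ is injective. This is the Weil--Petersson metric of the family of categories.
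\end{rmk}

\begin{rmk}
Theorem \ref{thm:A} falls short of the conjecture of \cite{KKP} in two ways. First, it gives a real structure and a lattice over $\cO_K$. We do not prove that $K=\mathbb Q$, nor do we compare with topological $K$-theory. Second, it needs several moduli. If $\dim A_1=1$ then $x^{d+1}\mapsto x^{d-1}$ defines a nonzero map $I\to A$ of degree $-2$, so one-parameter families are never inflexible.
\end{rmk}

The categories enter the proof through one fact, due to Petrov, Vaintrob and Vologodsky \cite{PVV}: modulo $p$, the $p$-curvature of $\nabla$ is the Frobenius pullback of $\theta$. We call this \emph{Katz's formula}, after \cite{Katz72} (see Definition \ref{def:katz}). The rest of the argument proves the following.

\begin{main}\label{thm:C}
Let $(V,\nabla,F,Q)$ be any self-dual filtered connection of weight $d$ on $S$ (Definition \ref{def:sd}) which satisfies Katz's formula, is inflexible at one point, and has semisimple monodromy. Then the conclusions of Theorem \ref{thm:A} hold.
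\end{main}

Here is the idea. Inflexibility says that the commuting nilpotent operators $\theta_v$ have no self-dual deformation which fails to be nilpotent. By Katz's formula the same is true of the $p$-curvature, and this forces $V$ to be rigid. The Cartier transform of $V$ is then a stable \emph{graded} Higgs bundle, generically isomorphic to $E$. A Higgs bundle with these properties therefore exists over $\C$, and it comes from a polarized variation. Finally, inflexibility implies that a self-dual filtered connection is locally determined by its graded Higgs bundle. So this variation is locally isomorphic to $V$.

Several ideas are borrowed from earlier work:
\begin{itemize}
\item Simpson \cite{Si} proved that rigid local systems underlie variations of Hodge structures, and we use his way of producing a grading. His theorem does not say that a filtration given in advance is the Hodge filtration.
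\item The use of the Cartier transform to relate filtered connections and graded Higgs bundles follows Lan, Sheng and Zuo \cite{LSZ19}. Esnault and Groechenig \cite{EG} use it to obtain Frobenius structures from rigidity. Our argument goes from $p$-curvature to rigidity.
\item Inflexibility is the even half of the `trivial negative tangents' condition on Hilbert schemes of points \cite{IE,Je}. Lemma \ref{lem:nil} adapts the argument used there.
\item Lemma \ref{lem:fub} is a rigidity statement of Fubini type, in the tradition of \cite{HY,Ro}.
\item The second half of the proof of Proposition \ref{prop:rig0} is Katz's cyclic vector argument \cite{Katz70}, applied to a valuation on the parameter space.
\end{itemize}

Section \ref{sec:loc} contains the local theory. In Section \ref{sec:p} we reduce Theorem \ref{thm:A} to Theorem \ref{thm:C} and prove rigidity. Section \ref{sec:higgs} constructs the Higgs bundle. Part \eqref{it:HR} is proved in Section \ref{sec:HR}, and parts \eqref{it:rig} and \eqref{it:int} are completed in Section \ref{sec:int}. Corollary \ref{cor:B} is proved in Appendix \ref{app}.

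\section{Self-dual filtered connections: local theory}\label{sec:loc}

\subsection{Definitions}

\begin{defn}\label{def:sd}
A \emph{self-dual filtered connection} of weight $d$ consists of a vector bundle $V$ with a flat connection $\nabla$; subbundles $V=F^0\supset\dots\supset F^{d+1}=0$ with $\nabla F^j\subset\Omega^1\otimes F^{j-1}$; and a perfect flat $(-1)^d$-symmetric pairing $Q$ with $(F^j)^\perp=F^{d+1-j}$. These data are algebraic unless we say that they are holomorphic.
\end{defn}

\begin{defn}
Let $T$ be a finite-dimensional vector space over a field $\kappa$ of characteristic not $2$. A \emph{Hodge module of weight $d$} over $\kappa$, in the sense of this paper, is a finite-dimensional graded space $E=\bigoplus_{j=0}^dE^j$ with a $(-1)^d$-symmetric form $Q$ pairing $E^j$ perfectly with $E^{d-j}$ and trivially with the other summands, together with commuting $Q$-skew operators $\theta_v$ of degree $-1$, depending linearly on $v\in T$.
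\end{defn}

The fibres of $\gr_FV$ are Hodge modules. Definition \ref{def:inflex} makes sense for any Hodge module, and it is insensitive to field extension. A cyclic Hodge module is indecomposable as an ungraded $P$-module, because its endomorphism ring $A$ is local.

\begin{lem}\label{lem:isom}
Let $\kappa$ be algebraically closed. Let $Q_1,Q_2$ be perfect $(-1)^d$-symmetric forms on a finite-dimensional $P$-module, such that each $\theta_v$ is skew for both. Then some $P$-linear automorphism takes $Q_1$ to $Q_2$.
\end{lem}
\begin{proof}
Write $Q_2(x,y)=Q_1(x,ay)$. Then $a$ is invertible, $P$-linear and $Q_1$-self-adjoint. It has a square root $b$ which is a polynomial in $a$, and $Q_2(x,y)=Q_1(bx,by)$.
\end{proof}

\subsection{The Koszul complex}

For a Hodge module $E$, let $\fg^m$ be the space of $Q$-skew endomorphisms of degree $m$. Bracketing with $\theta\in T^\vee\otimes\fg^{-1}$ gives complexes
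\begin{equation}\label{eq:K}
\fg^{w}\longrightarrow T^\vee\otimes\fg^{w-1}\longrightarrow\textstyle\bigwedge^2T^\vee\otimes\fg^{w-2}.
\end{equation}

\begin{lem}\label{lem:kos}
If $E$ is inflexible, then \eqref{eq:K} is exact for all $w\geq1$. In a family of Hodge modules, given by vector bundles on a $\Z[1/2]$-scheme, inflexibility is an open condition.
\end{lem}
\begin{proof}
Let $E\cong A=P/I$ be cyclic. The Koszul complex $\bigwedge^\bullet T^\vee\otimes\End E$ computes $\Ext^\bullet_P(A,A)$, and $\Ext^1_P(A,A)=\Hom_P(I,A)$. So if we replace $\fg$ by $\End E$ in \eqref{eq:K}, the middle cohomology is $\Hom_P(I,A)_{-w}$. Cyclicity is an open condition, and only finitely many $w$ occur, so the second claim follows by semicontinuity.

The complex \eqref{eq:K} is a direct summand of the one for $\End E$. This gives exactness for even $w$.

For odd $w$ we use the explicit form of the isomorphism. A cocycle $\delta$ gives commuting operators $\theta+\epsilon\delta$ over $\kappa[\epsilon]/\epsilon^2$. For $f\in I$, the operator $f(\theta+\epsilon\delta)$ is $\epsilon$ times multiplication by an element $\varphi(f)\in A$, and $\varphi$ is the class of $\delta$. Let $\iota$ be the involution which is $(-1)^m$ on $P_m$ and $A_m$. If $\delta$ is skew, the adjoint of $f(\theta+\epsilon\delta)$ is $(\iota f)(\theta+\epsilon\delta)$. The adjoint of multiplication by $a$ is multiplication by $\iota a$. Hence $\varphi\iota=\iota\varphi$. Since $\varphi$ has odd degree, it vanishes.
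\end{proof}

\subsection{Two consequences}

\begin{lem}\label{lem:nil}
Let $E$ be an inflexible Hodge module. Let $\theta(t)\in T^\vee\otimes\fg[\![t]\!]$ be a commuting family of skew operators with $\theta(0)=\theta$. Then every $\theta_v(t)$ is nilpotent.
\end{lem}
\begin{proof}
It suffices to show, for each $n\ge 1$, that after conjugating by an isometry congruent to $1$ modulo $t$, we have $\theta(t)\in T^\vee\otimes\fg^{<0}[\![t]\!]$ modulo $t^n$. For then $\theta_v(t)^{d+1}\equiv0$ modulo every power of $t$.

The case $n=1$ is given. Suppose it holds for $n$, and write
\[\theta(t)\equiv\theta_-(t)+t^n\delta \pmod{t^{n+1}},\]
with $\theta_-$ taking values in $\fg^{<0}$ and $\delta\in T^\vee\otimes\fg^{\geq0}$. The bracket $[\theta_-,\theta_-]$ takes values in $\fg^{\le-2}$, and $[\theta,\delta]$ takes values in $\fg^{\geq-1}$. So the equation $[\theta(t),\theta(t)]=0$ implies $[\theta,\delta]=0$. By Lemma \ref{lem:kos}, $\delta=[\theta,\xi]$ for some $\xi\in\fg^{\ge1}$. Conjugation by the isometry $(1+t^n\xi/2)(1-t^n\xi/2)^{-1}$ removes $\delta$.
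\end{proof}

\begin{lem}\label{lem:fub}
Let $V$ and $V'$ be holomorphic self-dual filtered connections on a Stein manifold. Suppose that their graded bundles, with $\theta$ and $Q$, are isomorphic, and are inflexible at every point. Then $V\cong V'$, compatibly with $\nabla$, $F$ and $Q$.
\end{lem}
\begin{proof}
Let $(E,\theta,Q)$ be the common graded bundle. A splitting of $F$ identifies $V$ with $E$. The pairing of $V$ becomes $Q(x,ay)$, where $a$ is self-adjoint and $a-1$ strictly raises degrees. Correcting the splitting by $a^{-1/2}$, we may assume that $a=1$. Do the same for $V'$.

We now have two flat connections on $E$, and $\nabla'-\nabla=\sum_{m\geq0}\delta_m$ with $\delta_m\in\Omega^1\otimes\fg^m$. Let $\delta_m$ be the first nonzero term. The component of degree $m-1$ in the difference of the curvatures is $[\theta,\delta_m]$, so this vanishes.

The complex \eqref{eq:K} with $w=m+1$ is exact at each point. Its maps therefore have constant rank, and it is exact on global sections, since the base is Stein. Thus $\delta_m=[\theta,\xi]$ for a section $\xi$ of $\fg^{m+1}$. The gauge transformation $\exp(\pm\xi)$, with the appropriate sign, preserves $F$ and $Q$, removes $\delta_m$, and changes only terms of higher degree otherwise. After finitely many steps $\nabla'=\nabla$.
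\end{proof}

\section{Reduction modulo $p$}\label{sec:p}

\subsection{Katz's formula}

We spread out all algebraic data over a finitely generated subring $\Lambda\subset\C$ which is smooth over $\Z$, and we enlarge $\Lambda$ when necessary. A statement holds \emph{for general $k$} if it holds for all points $\Lambda\to k=\overline{\mathbb F}_p$ of a dense open subset of $\Spec\Lambda$. In particular, $p$ may be assumed large.

The $p$-curvature of a flat connection in characteristic $p$ is $\psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$. It is a linear map $\Fr^*T\to\End V$, whose values commute with each other and are skew for any flat pairing.

\begin{defn}\label{def:katz}
A filtered connection $V$ satisfies \emph{Katz's formula} if, for general $k$, the modules $(V_k,\psi)$ and $\Fr^*(E_k,\theta)$ are isomorphic over an algebraic closure of the function field $k(S)$.
\end{defn}

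The grading gives $(E,\theta)\cong(E,-\theta)$, so signs do not matter here. The property is preserved by \'etale pullback. It implies that $\psi$ is nilpotent for general $k$. Katz's theorem \cite[Theorem 13.0]{Katz70}, applied on curves, then shows that $V$ has regular singularities and quasi-unipotent local monodromy.

\begin{prop}\label{prop:katz}
A variable part of $\cH$ which is cyclic at one point satisfies Katz's formula. Hence Theorem \ref{thm:C} implies Theorem \ref{thm:A}.
\end{prop}
\begin{proof}
By \cite{To}, $\cC$ spreads out to a smooth and proper $\mathsf{dg}$ algebra over $\cO(S_\Lambda)$. After enlarging $\Lambda$, its Hochschild homology is projective and its Hodge-to-de Rham spectral sequence degenerates. So $\cH$ and $\gr\cH$ commute with reduction to $k$.

We use \cite[Theorem 1]{PVV}, which says the following. If a smooth and proper $\mathsf{dg}$ algebra over $\cO(S_k)$ lifts to a lift of $S_k$ over $W_2(k)$, and $\HH_m=0$ for $|m|>p-2$, then its periodic cyclic homology with the Gauss--Manin connection is the inverse Cartier transform of its Hochschild homology with the Kodaira--Spencer operator. The lift exists because $\Lambda$ is smooth over $\Z$, and the vanishing holds for large $p$. The $p$-curvature of an inverse Cartier transform is $-\Fr^*\theta$ \cite[Theorem 2.8]{OV}. So $\cH$ satisfies Katz's formula.

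In particular $N$ has regular singularities. As its monodromy is finite, it becomes trivial on a finite \'etale cover, and its $p$-curvature vanishes for general $k$. At the geometric generic point, $\Fr^*E$ is thus a direct summand of $(V_k,\psi)\oplus(N_k,0)$. It is cyclic, hence indecomposable, and its dimension is $r>1$. By the Krull--Schmidt theorem it is a summand of $(V_k,\psi)$, and the dimensions agree.
\end{proof}

\begin{example}
Semisimplicity cannot be omitted from Theorem \ref{thm:C}. Let $A$ be an inflexible quotient of $\C[x_1,\dots,x_h]$. On the torus $(\C^*)^h$, give the trivial bundle with fibre $A$ the connection $d+\sum x_a\,dq_a/q_a$ and the obvious filtration and pairing. Then $\psi(q_a\partial_{q_a})=-x_a$, so Katz's formula holds. The monodromy is unipotent and nontrivial, so there is no polarization.
\end{example}

For the rest of Sections \ref{sec:p}--\ref{sec:pol}, $V$ satisfies the hypotheses of Theorem \ref{thm:C}. By Lemma \ref{lem:kos}, $E_k$ is inflexible at the generic point of $S_k$ for general $k$.

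\begin{lem}\label{lem:irr}
The pullback of $V$ to any connected finite \'etale cover of a nonempty Zariski-open subset of $S$ is irreducible.
\end{lem}
\begin{proof}
The pullback is still semisimple. A decomposition of the local system is algebraic, by regularity \cite{De70}, so it would reduce to a decomposition of $(V_k,\psi)$. But this module is generically isomorphic to the indecomposable module $\Fr^*E_k$.
\end{proof}

A finitely generated linear group has a neat subgroup of finite index \cite[Theorem 6.11]{Ra}, and quasi-unipotent elements of a neat group are unipotent. \emph{Until the end of Section \ref{sec:higgs}, we replace $S$ by the corresponding finite \'etale cover.}

Choose a smooth projective $X\supset S$ with simple normal crossings boundary $D$, and an ample class $L$. Let $\bar V$ be Deligne's canonical extension of $V$ \cite{De70}. It is the unique extension to a vector bundle with a logarithmic connection whose residues are nilpotent. The form $Q$ extends to a perfect form on $\bar V$.

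\subsection{Rigidity in characteristic zero}

\begin{prop}\label{prop:rig0}
Let $B$ be a smooth connected complex algebraic curve. Let $\cW$ be a vector bundle on $S\times B$, with a flat connection along $S$ and a perfect flat $(-1)^d$-symmetric form. Suppose that $\cW_{b_0}\cong V$ as connections, for some $b_0\in B$. Then all the local systems $\cW_b$ are isomorphic to $V$.
\end{prop}
\begin{proof}
\emph{Step 1: the $p$-curvature of $\cW$ is nilpotent for general $k$.} Let $\kappa$ be an algebraic closure of $k(S)$ and let $t$ be a parameter at $b_0$. Pull $\cW_k$ back to $\kappa[\![t]\!]$. By Hensel's lemma there is a basis in which the form is constant. The $p$-curvature is then a commuting family of skew operators $\psi(t)$. By Katz's formula and Lemma \ref{lem:isom}, $\psi(0)$ together with the form is isomorphic to the inflexible Hodge module $\Fr^*E_k$. By Lemma \ref{lem:nil}, $\psi(t)$ is nilpotent. Since $S_k\times B_k$ is integral, $\psi$ is nilpotent everywhere on it.

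\emph{Step 2: a lattice at infinity.} By the Lefschetz theorem there is a smooth curve $\Gamma\subset S$ with $\pi_1(\Gamma)\to\pi_1(S)$ surjective. Restrict $\cW$ to $\Gamma\times B$. Let $\bar B$ be the smooth completion of $B$, and let $b\in\bar B\setminus B$. Let $\nu$ be the valuation of $\C(\Gamma\times B)$ along $\Gamma\times\{b\}$, with ring $\cO_\nu$. Fix a nonconstant $x\in\C(\Gamma)$ and put $\partial=d/dx$. This derivation preserves $\cO_\nu$ and kills $\C(B)$.

Choose a cyclic vector $e$ for the generic fibre of $\cW$, and write
\[\nabla_\partial^re=\sum_{m<r}a_m\nabla_\partial^me.\]
We claim that all $a_m$ lie in $\cO_\nu$. If not, then $\sigma:=\max_m\,(-\nu(a_m))/(r-m)$ is positive. After a ramified base change in $B$, there is $\pi\in\C(B)$ with $\nu(\pi)=\sigma$.

The vectors $(\pi\nabla_\partial)^me$, $m<r$, span an $\cO_\nu$-lattice preserved by $\pi\nabla_\partial$. Modulo the maximal ideal, this operator is linear, and its matrix $M$ is the companion matrix with entries $\pi^{r-m}a_m$. These entries do not all reduce to zero, so $M$ is not nilpotent. All of this remains true over general $k$. There $\partial^p=0$, so $(\pi\nabla_\partial)^p=\pi^p\psi(\partial)$. This operator is nilpotent by Step 1, and it reduces to $M^p$. The contradiction proves the claim.

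\emph{Step 3.} By the claim, the vectors $\nabla_\partial^me$ span a $\nabla$-stable $\cO_\nu$-lattice. Extend $\cW$ to a reflexive sheaf on the smooth surface $\Gamma\times\bar B$, having these lattices as its stalks along the added divisors. The extension is locally free. The connection along $\Gamma$ is regular in codimension one, hence everywhere.

The trace of the monodromy around a loop in $\Gamma$ is now a holomorphic function on $\bar B$, so it is constant. Every $\cW_b$ therefore has the same character as the irreducible local system $V$, and is isomorphic to it.
\end{proof}

\subsection{Rigidity in characteristic $p$}

Let $\mathfrak M$ be the stack over $\Lambda$ of rank $r$ vector bundles on $X$, equipped with a flat logarithmic connection with nilpotent residues and a perfect flat $(-1)^d$-symmetric form. It is algebraic and locally of finite type. Indeed, this is true of the stack of vector bundles, and the remaining data are parametrized by affine schemes of finite type.

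\begin{prop}\label{prop:rigp}
For general $k$, the following holds. If $B$ is a smooth connected curve over $k$ and $B\to\mathfrak M_k$ is a family containing $\bar V_k$, then the members over a nonempty open subset of $B$ are isomorphic to $\bar V_k$ as connections.
\end{prop}
\begin{proof}
Choose a smooth map $M\to\mathfrak M$ from a scheme of finite type over $\Lambda$, with a section $m_0$ mapping to $\bar V$. Let $Z\subset M$ be the locus where the connection is geometrically isomorphic to $\bar V$. It is constructible, being the image of a scheme of isomorphisms.

Any complex point on an irreducible component of $M_\C$ through $m_0$ is joined to $m_0$ by an irreducible curve. It lies in $Z$, by Proposition \ref{prop:rig0} and the uniqueness of the canonical extension. So $Z$ contains a neighbourhood of $m_0$ in the generic fibre. By constructibility, after localizing $\Lambda$ it contains an open neighbourhood $M^\circ$ of the whole section. The image of $B\times_{\mathfrak M}M^\circ\to B$ is the required open set.
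\end{proof}

\section{A stable graded Higgs bundle}\label{sec:higgs}

By a \emph{Hodge bundle} on $(X,D)$ we mean a graded vector bundle $G=\bigoplus G^j$, with a logarithmic Higgs field $\theta$ and a perfect form $Q$, whose fibres are Hodge modules of weight $d$. We call it \emph{good} if:
\begin{itemize}
\item[(G1)] For $m>0$, $\ch_m(G)$ has degree zero against every polynomial of complementary degree in $L$ and the Chern classes of $X$.
\item[(G2)] It is stable: every $\theta$-invariant subsheaf of rank strictly between $0$ and $r$ has negative $L$-degree.
\item[(G3)] At the geometric generic point, it is isomorphic to $E$ as a Hodge module.
\end{itemize}
The goal of this section is to find a good Hodge bundle over $\C$. We do not claim that it is obtained by extending $F$ over $\bar V$. Condition (G3) is only generic, which is why we never need to know how the isomorphism in Katz's formula behaves along $D$.

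\subsection{The Cartier transform}

Let $X_{k'}$ be the Frobenius twist of $X_k$. It is the fibre of $X$ over a conjugate point $k'$ of $\Lambda$. Let $\Fr\colon X_k\to X_{k'}$ be the relative Frobenius. Since $(X_k,D_k)$ lifts to $W_2(k)$, we have the inverse Cartier transform $C^{-1}$ \cite{OV,Sche}. We use its description by exponential twisting \cite{LSZ15}, \cite[Appendix]{LSYZ}.

Let $(G,\theta)$ be a nilpotent logarithmic Higgs sheaf on $X_{k'}$, torsion-free of rank at most $r$, with $p$ large. Then $C^{-1}(G,\theta)$ is glued from local pieces
\[\big(\Fr^*G,\ \nabla^{\mathrm{can}}+\zeta_\alpha(\Fr^*\theta)\big)\quad\text{by the maps}\quad\exp\big(h_{\alpha\beta}(\Fr^*\theta)\big),\]
where $\zeta_\alpha$ and $h_{\alpha\beta}$ are linear maps determined by local lifts of Frobenius. We need the following properties.
\begin{itemize}
\item The functor $C^{-1}$ is exact and commutes with duals. The $p$-curvature of $C^{-1}(G,\theta)$ is $-\Fr^*\theta$ on each piece.
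\item It is an equivalence from nilpotent logarithmic Higgs bundles to vector bundles with a flat logarithmic connection having nilpotent $p$-curvature and nilpotent residues, in ranks at most $r$.
\item We have $[C^{-1}(G,\theta)]=[\Fr^*G]$ in $K$-theory. To see this, filter $G$ so that $\theta$ vanishes on the graded pieces. In particular, $C^{-1}$ multiplies degrees by $p$.
\end{itemize}

\subsection{Characteristic $p$}

\begin{prop}\label{prop:goodp}
For general $k$, there is a good Hodge bundle on $X_{k'}$.
\end{prop}
\begin{proof}
Write $\bar V_k=C^{-1}(G,\theta)$. The form on $\bar V_k$ corresponds to a perfect $(-1)^d$-symmetric form $Q$ on $G$ for which $\theta$ is skew. By Katz's formula, $(G,\theta)$ is isomorphic to $(E_{k'},\theta)$ at the geometric generic point, as an ungraded module.

\emph{Chern classes.} The rational Chern classes of $\bar V$ vanish, because its residues are nilpotent \cite[Appendix B]{EV}. The numbers in (G1) are constant over $\Spec\Lambda$, so they vanish for $\bar V_k$. They are $p^m$ times the corresponding numbers for $G$. This proves (G1).

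\emph{Stability.} The saturated subsheaves of nonnegative degree in the fibres of $\bar V$ over $\Spec\Lambda$ form a bounded family, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Invariance under $\nabla$ is a closed condition on the Quot scheme. In characteristic zero, no such subsheaf of rank strictly between $0$ and $r$ is invariant, since $V$ is irreducible. So there is none for general $k$. Applying $C^{-1}$ to a subsheaf of $G$ gives (G2). In particular, all endomorphisms of $(G,\theta)$ are scalars.

\emph{Grading.} The formulas for $C^{-1}(G,\lambda\theta)$ are polynomial in $\lambda$, and they preserve $\Fr^*Q$. They define a family $\mathbb G_m\to\mathfrak M_k$ containing $\bar V_k$. By Proposition \ref{prop:rigp}, $(G,\lambda\theta)\cong(G,\theta)$ for all but finitely many $\lambda\in k^*$. Choose such a $\lambda$ of multiplicative order greater than $2d$, and an automorphism $f$ of $G$ with $f\theta=\lambda\theta f$.

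The characteristic polynomial of $f$ is constant, as $X_{k'}$ is projective. So $G$ is a direct sum of generalized eigenbundles $G_\mu$, and $\theta$ maps $G_\mu$ into $G_{\lambda\mu}\otimes\Omega^1(\log D)$. At the geometric generic point $G$ is a cyclic module, and it has a generator $e$ lying in a single $G_{\mu_0}$. Then $P_me\subset G_{\lambda^m\mu_0}$, and the spaces $P_me$ for $0\le m\le d$ span $G$. The eigenvalues $\lambda^m\mu_0$ are distinct, so
\[G^{d-m}:=G_{\lambda^m\mu_0}\qquad(0\le m\le d)\]
defines a grading of $G$. The annihilator of $e$ is the annihilator $I$ of the module, so $e\mapsto\Omega$ is a graded isomorphism with $E_{k'}$ at the geometric generic point.

The operator $\theta$ is also skew for the perfect form $Q(f\cdot,f\cdot)$. This form is therefore $cQ$ for a scalar $c$, and $G_\mu$ pairs only with $G_{c/\mu}$. Generically $G^0$ is killed by $\theta$, so it is orthogonal to the image of $\theta$ and must pair with $G^d$. Thus $c=\lambda^d\mu_0^2$, and $G^j$ pairs only with $G^{d-j}$. So $G$ is a Hodge bundle.

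Finally, two graded forms of this kind on a cyclic module differ by a scalar. Rescaling $e$ by a square root gives (G3).
\end{proof}

\subsection{Characteristic zero}

\begin{prop}\label{prop:good0}
There is a good Hodge bundle on $X$ over $\C$.
\end{prop}
\begin{proof}
We first show that the bundles $G$ of Proposition \ref{prop:goodp} form a bounded family. By (G1), they have the Hilbert polynomial of $\cO_X^{\oplus r}$. Choose $a>0$ such that $\Omega^1_X(\log D)$ embeds in a sum of copies of $\cO(aL)$ in every fibre over $\Lambda$.

A proper nonzero step $G'$ in the Harder--Narasimhan filtration of the underlying sheaf has positive degree. By (G2), the map $G'\to(G/G')\otimes\Omega^1(\log D)$ is nonzero. Consecutive Harder--Narasimhan slopes therefore differ by at most $aL^{\dim X}$, and $\mu_{\max}(G)$ is bounded independently of $k$. Langer's theorem \cite{La1,La2} says that torsion-free sheaves with fixed Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family over $\Lambda$, in all characteristics at once.

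The grading, the Higgs field and the form are sections of $\mathcal Hom$ sheaves satisfying algebraic equations. So there is a family of Hodge bundles, over a scheme $B$ of finite type over $\Lambda$, which contains all those of Proposition \ref{prop:goodp}. The good closed points of $B$ have dense image in $\Spec\Lambda$. Hence they are dense in some integral closed subscheme $Z\subset B$ which dominates $\Spec\Lambda$. Choose a $\Lambda$-linear embedding of the function field of $Z$ into $\C$, and let $G$ be the corresponding Hodge bundle over $\C$.

Condition (G1) holds because the numbers involved are constant in families. A subsheaf violating (G2) would spread out flatly over a variety dominating $Z$, and so would violate (G2) at some good point.

For (G3), consider the set of $(z,s)\in Z\times_\Lambda S$ at which $G_{z,s}$ and $E_s$ are geometrically isomorphic as Hodge modules. It is constructible. It contains the generic point of the fibre over each good $z$, so it is dense. As $Z\times_\Lambda S$ is irreducible, the set contains its generic point. This proves (G3).
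\end{proof}

\section{The polarization}\label{sec:pol}

We return to the original $S$, and write $S'$ for the finite cover used above.

\subsection{The Hodge--Riemann relations}\label{sec:HR}

We say that a flat Hermitian form $\eta$ \emph{polarizes} a filtration $F$ if each fibre is the direct sum of the spaces $V^j:=F^j\cap(F^{j+1})^{\perp_\eta}$, and $(-1)^j\eta$ is positive definite on $V^j$.

\emph{Step 1: a polarized variation with graded bundle $G$.} Let $G$ be as in Proposition \ref{prop:good0}. We use Mochizuki's theorem \cite[Theorem 1.4]{Mo}. A stable logarithmic Higgs bundle with
\[c_1\cdot L^{\dim X-1}=\ch_2\cdot L^{\dim X-2}=0\]
has a pluri-harmonic metric on $X\setminus D$, adapted to the trivial parabolic structure, and this metric is unique up to a positive constant. Pluri-harmonicity means that $\nabla':=\nabla^{\mathrm{Chern}}+\theta+\theta^\dagger$ is flat.

For $|\tau|=1$, acting by $\tau^j$ on $G^j$ takes the metric to another such metric. By uniqueness it is preserved, so the $G^j$ are orthogonal. Similarly, $Q$ is an isomorphism of $G$ with its dual Higgs bundle, so it is an isometry up to a constant. Thus $Q$ is parallel for the Chern connection and $\theta^\dagger$ is $Q$-skew, whence $\nabla'Q=0$.

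With the filtration $F^j=\bigoplus_{m\ge j}G^m$, we obtain a holomorphic self-dual filtered connection $V'$ on $S'$ with graded bundle $G$. Multiplying the metric on $G^j$ by $(-1)^j$ gives a flat Hermitian form which polarizes it.

\emph{Step 2: comparison with $V$.} The isomorphism in (G3) is defined over a finite extension of $\C(S')$. So there are a nonempty affine open set $U\subset S$ and a connected Galois finite \'etale cover $U'\to U$, mapping to $S'$, over which $E$ and $G$ are isomorphic. We may assume that $E$ is inflexible throughout $U$. By Lemma \ref{lem:fub}, $V\cong V'$ over $U'$. Hence $F$ is polarized over $U'$ by a flat Hermitian form $\eta$ on $V$.

By Lemma \ref{lem:irr}, such a form is unique up to a positive constant. The finite group of deck transformations therefore fixes $\eta$, and $\eta$ descends to $U$. Since $\pi_1(U)\to\pi_1(S)$ is surjective, $\eta$ extends to a flat Hermitian form on $S$.

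\emph{Step 3: the real structure.} Define a flat antilinear automorphism $J$ of $V$ by
\[\eta(x,y)=i^{-d}Q(x,Jy).\]
By irreducibility $J^2$ is a scalar $c$, and $c$ is real because it commutes with $J$.

Work over $U$. Since $(F^{j+1})^\perp=F^{d-j}$, the map $J$ exchanges $(F^{j+1})^{\perp_\eta}$ and $F^{d-j}$. So $JV^j=V^{d-j}$ and $V^j=F^j\cap JF^{d-j}$. For $0\ne x\in V^j$ we have
\[\eta(Jx,Jx)=c\,i^{-d}Q(Jx,x)=(-1)^dc\,\eta(x,x).\]
The left side has sign $(-1)^{d-j}$, so $c>0$. Rescale $\eta$ so that $c=1$, and put $\bar x:=Jx$. Then
\[Q(\bar x,\bar y)=i^d\,\overline{\eta(y,\bar x)}=(-1)^d\,\overline{Q(y,x)}=\overline{Q(x,y)},\]
so $Q$ is real. For $0\neq x\in V^j$,
\[i^{2j-d}Q(x,\bar x)=(-1)^j\eta(x,x)>0.\]
This is \eqref{eq:HR} over $U$.

\emph{Step 4: the remaining points.} Given $s\in S\setminus U$, choose a holomorphic disc through $s$ whose other points lie in $U$. On the punctured disc we have a polarized variation with trivial monodromy. Its period map extends to a holomorphic map from the whole disc \emph{into the period domain} \cite[Corollary 4.11]{Schm}. By continuity in the flag variety, the value at the centre is $F_s$. So \eqref{eq:HR} holds at $s$.

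Any other flat real structure is $c'J$ with $|c'|=1$, by irreducibility, and \eqref{eq:HR} forces $c'>0$. This proves part \eqref{it:HR}.

\subsection{Cohomological rigidity and integrality}\label{sec:int}

Irreducibility is Lemma \ref{lem:irr}. Since $H^1(S,\fg)$ injects into $H^1(S',\fg)$, we may prove the vanishing on $S'$.

By part \eqref{it:HR}, $\fg$ is a polarized real variation of weight $0$, with unipotent local monodromy. So $H^1(S',\fg)$ has a real mixed Hodge structure with weights at least $1$, whose Hodge filtration is induced by the filtration $F$ on the logarithmic de Rham complex of $\fg$ \cite{Sa}.

Let $U\subset S'$ be a nonempty affine open set on which $E$ is inflexible. Over $U$, the subcomplex $F^1$ of the de Rham complex has a finite filtration whose graded pieces begin with the complexes \eqref{eq:K}, $w\ge1$. By Lemma \ref{lem:kos}, its first hypercohomology on $U$ vanishes. Thus $F^1H^1(S',\fg)$ restricts to zero in $H^1(U,\fg)$. This restriction map is injective, because $\pi_1(U)\to\pi_1(S')$ is surjective. So $F^1H^1(S',\fg)=0$.

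A nonzero real Hodge structure of positive weight has $F^1\neq0$. Applying this to the graded pieces of the weight filtration gives $H^1(S',\fg)=0$. This proves part \eqref{it:rig}.

For part \eqref{it:int}, pass to a further cover if necessary, so that the monodromy lies in $Sp_r$ or $SO_r$. These groups are semisimple here, since inflexibility forces $\dim A_1\geq2$ and so $r\ge4$. Klevdal and Patrikis \cite[Theorem 1.2]{KP} prove that an irreducible local system for such a group, with quasi-unipotent local monodromy and $H^1(X,j_{!*}\fg)=0$, is conjugate to one defined over the integers of a number field. Here $j$ is the inclusion of $S'$ in $X$. Their hypothesis holds because $H^1(X,j_{!*}\fg)$ injects into $H^1(S',\fg)$.

Every element of the monodromy group over $S$ has a power in the subgroup just considered, so its eigenvalues are algebraic integers. A finitely generated irreducible linear group whose traces are algebraic integers is conjugate into $GL_r(\cO_K)$ for some $K$ \cite{Ba}. This completes the proof of Theorem \ref{thm:C}, and hence of Theorem \ref{thm:A}. \qed

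\appendix

\section{Inflexible quadrics and cubics}\label{app}

A map $I\to A$ of degree at most $-2$ kills the linear forms in $I$. So inflexibility is unchanged if we replace $T$ by $A_1$, and we assume that $I_1=0$.

\begin{lem}\label{lem:crit}
Suppose that the ideal $(I_2)$ contains $P_{d+1}$, and that every $P$-linear map $I\to A$ of degree $-2$ vanishes on $I_2$. Then $A$ is inflexible.
\end{lem}
\begin{proof}
Let $\varphi\colon I\to A$ have degree $-w$, with $w\geq2$. It vanishes on $I_2$, hence on $P_m$ for all $m>d$. If $g\in I_m$ with $m\le d$, then $\varphi(g)\in A_{m-w}$ is killed by $P_{d+1-m}$. Since $A$ is Gorenstein with socle in degree $d$, and $(m-w)+(d+1-m)\le d$, this forces $\varphi(g)=0$.
\end{proof}

Let $\varphi\colon I\to A$ have degree $-2$. If $x,y,z$ are linear forms, with $y,z$ independent and $xy,xz\in I$, then $\varphi(xy)z=\varphi(xz)y$ in $A_1$. Therefore
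\begin{equation}\label{eq:red}
\varphi(xy)=\varphi(xz)=0.
\end{equation}

\begin{lem}\label{lem:quad}
If $d=2$ and $\dim A_1\geq3$, then $A$ is inflexible.
\end{lem}
\begin{proof}
The Yukawa coupling is a nondegenerate quadratic form on $A_1$. In an orthonormal basis, $I_2$ is spanned by the products $x_ax_b$ and $(x_a+x_b)(x_a-x_b)$, with $a\neq b$. These generate $P_3$. Each is a product $xy$ with $y\in x^\perp$, and $\dim x^\perp\ge2$. Apply \eqref{eq:red} and Lemma \ref{lem:crit}.
\end{proof}

\begin{lem}\label{lem:cub}
Let $d=3$ and $h\geq5$. The cubic forms in $h$ variables which are not cones, and whose algebra $A$ is inflexible, form a dense Zariski-open set $\mathcal U_h$.
\end{lem}
\begin{proof}
A cubic which is not a cone has an algebra with Hilbert function $(1,h,h,1)$. So the set is open by Lemma \ref{lem:kos}, and we need one example.

Index the variables by $a\in\Z/h$. Let $Y$ take the value $1$ on each monomial $x_a^2x_{a+1}$, and $0$ on all other cubic monomials. Both $x_{a-1}^2$ and $x_ax_{a+1}$ are dual to $x_a$. So $Y$ is not a cone, and $I_2$ is spanned by
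\[x_ax_b\quad(b\ne a,\ a\pm1)\qquad\text{and}\qquad q_a:=x_{a-1}^2-x_ax_{a+1}.\]

Let $\varphi$ have degree $-2$. Since $h\ge5$, each $x_a$ occurs in at least two of the monomials, and $\varphi$ kills them by \eqref{eq:red}. The monomials $x_{a-1}x_{a+2}$ and $x_ax_{a+2}$ are among them, again because $h\ge5$. The identity
\[x_{a+2}\,q_a=x_{a-1}\,(x_{a-1}x_{a+2})-x_{a+1}\,(x_ax_{a+2})\]
then gives $\varphi(q_a)x_{a+2}=0$, so $\varphi(q_a)=0$.

Modulo $(I_2)$, a nonzero monomial involves at most two adjacent variables. Moreover
\[x_a^3\equiv x_ax_{a+1}x_{a+2}\equiv0,\qquad x_a^2x_{a+1}^2\equiv x_a^2x_{a+2}x_{a+3}\equiv0.\]
So $(I_2)$ contains $P_4$, and Lemma \ref{lem:crit} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The Calabi--Yau structure identifies $\HH_{d-m}(\cC_s)$ with $\HH^m(\cC_s)$, compatibly with the action of $\HH^\bullet(\cC_s)$. By connectedness, $E^d_s$ is a line $\C\Omega$. In both cases the vectors $\theta_v\Omega$ span $E^{d-1}_s$.

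If $d=2$, then $Q(\Omega,\theta_v\theta_{v'}\Omega)=-Q(\theta_v\Omega,\theta_{v'}\Omega)$, and $Q$ is nondegenerate on $E^1_s$. So the vectors $\theta_v\theta_{v'}\Omega$ span $E^0_s$, and $V$ is cyclic at $s$. It is inflexible by Lemma \ref{lem:quad}.

If $d=3$, the Yukawa coupling is a nonzero multiple of $\xi\mapsto\xi^3$. As this is not a cone, no nonzero vector of $E^2_s$ is orthogonal to all the $\theta_v\theta_{v'}\Omega$. These vectors therefore span $E^1_s$, and $\cH$ is cyclic at $s$. It is inflexible by the definition of $\mathcal U_h$ in Lemma \ref{lem:cub}.

In both cases Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
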